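# Compactness for the Vafa–Witten equations on Kähler manifolds, with no bound on the Higgs field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sequence of solutions of the Vafa–Witten equations on a fixed bundle over a compact Kähler manifold has a subsequence whose connections converge smoothly, up to gauge, outside a proper analytic subset. There is no hypothesis on the rank, the dimension, the energy, the Higgs fields or the spectral covers. The limit extends to a reflexive sheaf, and its metric has moderate growth. The proof rests on a Morrey bound for $[\phi,\phi^*]$ that is independent of the size of $\phi$.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$. Let $L$ be a Hermitian holomorphic line bundle and $(E,H)$ a Hermitian vector bundle of rank $r\ge2$. A *solution* is a unitary connection $A$ on $E$ together with a section $\phi$ of $\operatorname{End}E\otimes L$ such that

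$$F_A^{0,2}=0,\qquad \bar\partial_A\phi=0,\qquad \sqrt{-1}\Lambda F_A+[\phi,\phi^*]=\mu\,\mathrm{id}.\tag{1}$$

The constant $\mu$ is topological. For $L=K_X$ these are the Vafa–Witten equations.

### Previous results

If $\|\phi_i\|_{L^2}$ is bounded along a sequence of solutions, Uhlenbeck compactness applies (Mares [Ma], Chen [C]). If $\|\phi_i\|_{L^2}\to\infty$, the curvature can be unbounded in $L^2$. In that case put $\rho_i=\phi_i/\|\phi_i\|_{L^2}$.

- Taubes [Tau] proved that, for $SU(2)$ and $SO(3)$ on a four-manifold, the normalized Higgs fields subconverge to a $\mathbb Z/2$ harmonic 2-form. He stresses that he obtains no convergence of the connections (Remark 2) and notes the lack of local curvature bounds (§1a).
- Chen's main theorem [C] treats Kähler manifolds in any rank. It gives convergence of $\rho_i$ in $C^0$, and of its covariant derivative in $L^2$, away from the discriminant locus $\Delta_{b_\infty}$ of the limiting spectral cover. It does not give convergence of $A_i$, and it is vacuous if $\Delta_{b_\infty}=X$.
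- Convergence of the connections was known under assumed curvature bounds; see Tanaka [Tan].
- On curves much more is known [MSWW, Mo, MS]. Sagman and Smillie [SS] treat rays $(\mathcal E,t\phi)$ with arbitrary $\phi$. Their estimates assume that all nonzero eigenvalue differences are comparable.
- For the related Hitchin–Simpson equations, He [He] proves convergence of the connections when $\Delta_{b_\infty}\ne X$. Those equations have a topological energy identity that is not available for (1) when $n\geq2$.

### New results

Let $\lambda_1,\dots,\lambda_r$ be the eigenvalues of $\phi$. The coefficients of $\prod_{j\ne k}(t-(\lambda_j-\lambda_k))$ are holomorphic sections of powers of $L$. Let $\mathfrak d_\phi\in H^0(X,L^\ell)$ be the last coefficient that is not identically zero, so $0\le\ell\le r(r-1)$. Set

$$D_\phi=\{\mathfrak d_\phi=0\},\qquad d_\phi=\min\{1,\operatorname{dist}(\cdot,D_\phi)\}.$$

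The set $D_\phi$ is always a hypersurface, possibly empty. Off $D_\phi$, the distinct eigenvalues are locally holomorphic with constant multiplicities, and $\pm\mathfrak d_\phi$ is the product of the nonzero $\lambda_j-\lambda_k$.

**Theorem A.** There is a constant $C$, depending only on $(X,\omega)$, $L$ and the topological type of $E$, such that every solution satisfies:

(a) $|[\phi,\phi^*]|\le Cd_\phi^{-2}$.

(b) $\int_{B_s(x)}|[\phi,\phi^*]|\le Cs^{2n-2}$ for all $x\in X$ and $0<s\le1$.

(c) $\int_{\{d_\phi\ge\varepsilon\}}|F_A|^2\le C\varepsilon^{-2}$ for $0<\varepsilon\le1$, and $\operatorname{vol}\{|F_A|>t\}\le C/t$ for $t>0$.

The exponents are sharp (§8).

**Theorem B.** Let $(A_i,\phi_i)$ be any sequence of solutions. After passing to a subsequence, there are

- a hypersurface $D$, possibly empty, defined by a nonzero section of some $L^\ell$ with $\ell\le r(r-1)$,
- an analytic subset $Z\subset X$ of codimension at least two, and
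- numbers $\gamma_i\to\infty$,

with the following properties.

1. **Splitting.** Let $Y\subset X\setminus D$ be compact and let $i$ be large. Over $Y$ the spectrum of $\phi_i$ is partitioned into clusters, with locally labelled holomorphic spectral projectors $P_{i,a}$ and mean eigenvalues $\zeta_{i,a}$. Put $\psi_i=\phi_i-\sum_a\zeta_{i,a}P_{i,a}$. Then $|\psi_i|\le C_Y$, $\ |\zeta_{i,a}-\zeta_{i,b}|\ge\gamma_i/C_Y$ for $a\ne b$, and
$$\sup_Y\sum_a|P_{i,a}-P_{i,a}^*|^2+\int_Y\sum_a|\nabla_{A_i}P_{i,a}|^2\le C_Ye^{-\gamma_i/C_Y}.$$

2. **Convergence.** On $X^\circ=X\setminus(D\cup Z)$, up to unitary gauge,
$$(A_i,\psi_i,\{P_{i,a}\})\longrightarrow(A_\infty,\psi_\infty,\{P_a\})\quad\text{in }C^\infty_{\rm loc}.$$
The pair $(A_\infty,\psi_\infty)$ solves (1). The $P_a$ are parallel orthogonal projections commuting with $\psi_\infty$. For each $k\ge1$, $\nabla_{A_i}^kP_{i,a}$ decays exponentially in $\gamma_i$, locally uniformly on $X^\circ$. If $\|\phi_i\|_{L^2}\to\infty$, then also $\rho_i\to\rho=\sum\zeta_aP_a$ in $C^\infty_{\rm loc}$, with $\zeta_a$ holomorphic and $\|\rho\|_{L^2}=1$.

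3. **Extension.** The limiting holomorphic bundle extends to a reflexive sheaf $\mathcal E_\infty$ on $X$. Off $Z$ this sheaf is locally free and has a smooth metric $K_\infty$ with $F_{K_\infty}\in L^2$ and $\Lambda F_{K_\infty}\in L^\infty$. With $d=\min\{1,\operatorname{dist}(\cdot,D)\}$, the limiting metric $H_\infty$ satisfies
$$C^{-1}d^{C}K_\infty\le H_\infty\le Cd^{-C}K_\infty .$$
The fields $\psi_\infty$ and $\rho$ extend meromorphically to $X$, with poles only on $D$.

4. **No bubbling for simple spectrum.** If all $P_a$ have rank one, then $Z\subset D$, $\psi_\infty=0$, and $A_\infty$ is Hermitian–Yang–Mills. This happens whenever $\|\phi_i\|_{L^2}\to\infty$ and $\Delta_{b_\infty}\ne X$. In that case $D=\Delta_{b_\infty}$ and $\gamma_i\asymp\|\phi_i\|_{L^2}$.

Convergence up to gauge means convergence after unitary bundle isomorphisms defined over an exhaustion by compact sets.

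In the setting of Chen's theorem, Theorem B therefore gives smooth convergence of both $A_i$ and $\rho_i$ on all of $X\setminus\Delta_{b_\infty}$. It also covers the case $\Delta_{b_\infty}=X$.

**Corollary C.** Suppose $r=2$, $\operatorname{tr}\phi_i=0$ and $\|\phi_i\|_{L^2}\to\infty$. Along a subsequence, $\det\rho_i\to q\neq0$ in $H^0(X,L^2)$, and $(A_i,\rho_i)$ converges up to gauge in $C^\infty_{\rm loc}$ on the whole set $\{q\ne0\}$. The limiting connection is Hermitian–Yang–Mills and locally abelian.

For equation (1) on Kähler surfaces, this supplies the convergence left open in Taubes's Remark 2.

### Method

Part (a) of Theorem A is a multiscale version of the estimates of Simpson [Si], Mochizuki [Mo], Chen [C] and Sagman–Smillie [SS]. Part (b) comes from two explicit, almost subharmonic functions of $\phi$. We then discard $\phi$ and run Donaldson's heat flow on the underlying bundle. As in Bando–Siu [BS], the flow turns an $L^1$ bound on $\Lambda F$ into an $L^\infty$ bound. Away from $D_\phi$, it moves the metric only a bounded distance in unit time.

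## 2. Conventions and the spectral cover

Until §7, the positive constants $c,C$ are independent of the solution. We multiply $\omega$ by a large constant and the metric of $L$ by its inverse. We may then assume that balls of radius $10$ are convex and lie in nearly Euclidean holomorphic charts. Matrix norms are Hilbert–Schmidt norms. In pointwise computations we trivialize $L$ by a unit vector.

Put $\Delta=\sqrt{-1}\Lambda\partial\bar\partial$. A holomorphic section $\xi$ of a Hermitian holomorphic bundle satisfies $\Delta|\xi|^2=|\partial\xi|^2-\langle\sqrt{-1}\Lambda F\xi,\xi\rangle$. Where $\xi\ne0$, this gives

$$\Delta\log|\xi|^2\ge-\langle\sqrt{-1}\Lambda F\xi,\xi\rangle/|\xi|^2.\tag{2}$$

If $g$ commutes with $\phi$, the Jacobi identity gives $\langle[[\phi,\phi^*],g],g\rangle=|[\phi^*,g]|^2$. So if $p$ and $R$ are holomorphic sections of $\operatorname{End}E$ and $\operatorname{End}E\otimes L$ commuting with $\phi$, then

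$$\Delta|p|^2=|\partial_Ap|^2+|[\phi^*,p]|^2,\qquad \Delta|R|^2\ge|[\phi^*,R]|^2-C|R|^2.\tag{3}$$

We use two standard comparison principles. Let $f\ge0$ be smooth on $\overline{B_s}$, with $s\le1$ and $\delta s\ge c$.

- **(M1)** If $\Delta f\ge cf^2-C\delta^4$, then $f\le C'\delta^2$ on $B_{s/2}$.
- **(M2)** If $\Delta f\ge c\delta^2f$, then $f\le e^{-c'\delta s}\sup f$ on $B_{s/2}$.

With $\varrho$ the distance to the centre, the barriers are $C''(\delta^2+s^2(s^2-\varrho^2)^{-2})$ and $\exp(c''\delta(\varrho^2-s^2)/s)$.

In §§2–6 write $d=d_\phi$. A *difference* is a local section $\sigma=\lambda-\lambda'$ of $L$ over $X\setminus D_\phi$, where $\lambda\neq\lambda'$ are eigenvalues. Let $\beta_1\ge\dots\ge\beta_\ell$ be the nonzero numbers $|\lambda_j-\lambda_k|$, listed with multiplicity. Let $\kappa_m$ be the mean of $\log\beta_m$ over $X$.

**Lemma 1.**

(i) $\operatorname{vol}(B_s(x)\cap\{d<\varepsilon\})\le C\varepsilon^2s^{2n-2}$ for $0<\varepsilon\le s\le2$. Hence $\int_{B_s(x)}d^{-1}\le Cs^{2n-1}$.

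(ii) Every difference satisfies $|\nabla\log|\sigma||\le C/d$.

(iii) $|\log\beta_m-\kappa_m|\le C\log(2/d)$.

*Proof.* Let $w$ be quasi-plurisubharmonic on $X$, with $\sqrt{-1}\partial\bar\partial w+C\omega\ge0$. The total mass of this closed positive current is cohomological. Lelong's monotonicity formula [De, Ch. III] therefore gives $|\Delta w|(B_s)\le Cs^{2n-2}$. The gradient of Green's function is $O(\operatorname{dist}^{1-2n})$. Applying Green's formula and summing over dyadic annuli, we get

$$\int_{B_s}|\nabla w|\le Cs^{2n-1}.\tag{4}$$

Take first $w=\log|\mathfrak d_\phi|$. By Poincaré–Lelong, $D_\phi$ has area at most $Cs^{2n-2}$ in $B_{3s}$. By Lelong's lower bound, it has area at least $c\varepsilon^{2n-2}$ in each ball of radius $\varepsilon/2$ centred on it. So an $\varepsilon$-separated subset of $D_\phi\cap B_{2s}$ has at most $C(s/\varepsilon)^{2n-2}$ points. This proves (i).

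Next take $w=\log(\beta_1\cdots\beta_m)$. Off $D_\phi$ it is locally a maximum of logarithms of norms of holomorphic sections of $L^m$. It is bounded above, so it extends to $X$ with $\sqrt{-1}\partial\bar\partial w\ge-C\omega$. By subtraction, (4) holds for each $\log\beta_m$.

Almost everywhere, $|\nabla\log|\sigma||\le\sum_m|\nabla\log\beta_m|$. On $B_{d(x)}(x)$ write $\sigma=fe$, with $e$ a fixed holomorphic frame of $L$. The coefficients of $\partial\log f$ are holomorphic. The mean value inequality and (4) give (ii).

By (4) and the Poincaré inequality, the means of $\log\beta_m$ over $B_s(x)$ and $B_{2s}(x)$ differ by at most $C$. Likewise its mean over $B_1(x)$ differs from $\kappa_m$ by at most $C$. By (ii), its oscillation on $B_{d(x)/2}(x)$ is bounded. Summing over dyadic scales gives (iii). ∎

## 3. Linear algebra

For an $r\times r$ matrix $M$ put $\nu(M)^2=|M|^2-\sum|\lambda_j|^2$. Thus $\nu=\nu(M)$ is the norm of the strictly upper triangular part of $M$ in any Schur basis. Commuting matrices have a common Schur basis, so $\nu$ is subadditive on them. An idempotent $p$ of rank $k$ satisfies

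$$\nu(p)^2=|p|^2-k=\tfrac12|p-p^*|^2.$$

For a nonempty proper subset $I$ of the spectrum of $M$, let $p_I$ be the spectral projector and $k_I$ its rank. Put

$$q_I=p_I-p_I^*,\qquad\delta_I=\operatorname{dist}(I,\operatorname{Spec}M\setminus I).$$

We call $\delta_I$ the *gap* of $p_I$.

**Lemma 2.**

(i) $\nu^2\le C|[M,M^*]|$.

(ii) $|p_I|\le C(1+\nu/\delta_I)^r$.

(iii) If $\nu\le K\delta_I$, then $\delta_I|q_I|\le C_K\nu$ and $\delta_I|q_I|\le C_K|[M^*,p_I]|$.

(iv) With $N_j=M-\lambda_j$, we have $\nu\le C\max_j|(N_jN_j^*)^{1/2}-(N_j^*N_j)^{1/2}|$.

*Proof.* Work in a Schur basis $e_1,\dots,e_r$. The first $k$ diagonal entries of $[M,M^*]$ sum to $\sum_{a\le k<b}|M_{ab}|^2$. This gives (i).

Write $M=M_0+M_1$ with $M_0$ diagonal and $M_1$ strictly upper triangular. Then

$$(z-M)^{-1}=\sum_{m=0}^{r-1}\big((z-M_0)^{-1}M_1\big)^m(z-M_0)^{-1}.$$

Integrate over the boundary $\Gamma$ of the $\delta_I/3$-neighbourhood of $I$, which has length at most $C\delta_I$. The term $m=0$ gives an orthogonal projector, and the $m$-th term is $O((\nu/\delta_I)^m)$. This proves (ii) and the first half of (iii).

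For the second half, write $p=p_I$ and use

$$[p,p^*]=\frac1{2\pi\sqrt{-1}}\int_\Gamma(z-M)^{-1}[M,p^*](z-M)^{-1}dz.$$

This gives $\delta_I|[p,p^*]|\le C_K|[M^*,p]|$. In a suitable orthonormal basis $p=\left(\begin{smallmatrix}1&T\\0&0\end{smallmatrix}\right)$. The off-diagonal blocks of $[p,p^*]$ are then $-T$ and $-T^*$, so $|[p,p^*]|\ge|q_I|$.

For (iv), let $\eta$ be the maximum on the right, and put $x_j=|N_j^*e_j|=(\sum_{b>j}|M_{jb}|^2)^{1/2}$. Then
$$x_j\le\eta+|N_je_j|\le\eta+\sum_{a<j}x_a.$$
Hence $x_j\le2^{j-1}\eta$. Since $\nu^2=\sum x_j^2$, this proves (iv). ∎

**The tree decomposition.** Choose a spanning tree of minimal total length on the set $\operatorname{Spec}M\subset\mathbb C$, and choose a root $\lambda_0$. Removing an edge $e$ cuts off a subset $I_e$ that does not contain $\lambda_0$. Let $c_e$ be the endpoint of $e$ in $I_e$ minus the other endpoint. Write $p_e,q_e,\delta_e$ for the data of $I_e$. Minimality of the tree gives $\delta_e=|c_e|$.

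For a set $\mathcal S$ of edges, define $R$ by

$$M=\lambda_0+\sum_{e\in\mathcal S}c_ep_e+R.\tag{5}$$

All the terms commute. Each eigenvalue of $R$ is a sum of some of the $c_e$ with $e\notin\mathcal S$.

The following facts hold for any decomposition (5) with commuting terms and idempotent $p_e$. First,

$$|\nu(M)-\nu(R)|\le\sum_{\mathcal S}|c_e||q_e|,\qquad [M^*,R]=[R^*,R]-\sum_{\mathcal S}\bar c_e[q_e,R].\tag{6}$$

Second,

$$[M^*,M]-[R^*,R]=\sum_{e\in\mathcal S}\big(c_e[R^*,q_e]-\bar c_e[q_e,R]\big)+\sum_{e,f\in\mathcal S}\bar c_ec_f[p_e^*,p_f].\tag{7}$$

Here $[p_e^*,p_f]=-[q_e,p_f]=[p_e^*,q_f]$, and we always use the expression containing the $q$ of the longer edge. So if $|p_e|\le C$ and $|R|\le C|c_e|$ for all $e\in\mathcal S$, then (7) has norm at most $C\sum_{\mathcal S}|c_e|^2|q_e|$.

Define

$$Q_I=\frac{|[M^*,p_I]|^2}{\sqrt{|p_I|^4-k_I^2}},$$

with $Q_I=0$ when $p_I=p_I^*$. In that case the numerator also vanishes.

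**Lemma 3.** For every $\tau>0$,
$$|[M,M^*]|\le C\Big(\tau^2+\nu^2+\sum_{I:\ \delta_I>\tau}Q_I\Big).$$

*Proof.* Take $\mathcal S=\{e:\delta_e>\tau+\nu\}$. For $e\in\mathcal S$, Lemma 2 gives $|p_e|\le C$ and $\delta_e|q_e|\le C\nu$. By (6), $|R|\le C(\tau+\nu)$ and $|[M^*,R]|\le C(\tau+\nu)^2$. Lemma 2(iii) also gives
$$\sqrt{|p_e|^4-k_{I_e}^2}\le C|q_e|\le C\delta_e^{-1}|[M^*,p_e]|,$$
so $\delta_e|[M^*,p_e]|\le CQ_{I_e}$. Now use $[M^*,M]=[M^*,R]+\sum_{\mathcal S}c_e[M^*,p_e]$. ∎

## 4. The pointwise estimate

**Proposition 4.** On $X\setminus D_\phi$ we have $\nu(\phi)\le C/d$. Moreover, $|q_I|\le Ce^{-cd\delta_I}$ wherever $\delta_I\ge1/d$.

*Proof.* Fix $x$ and put $s=c_0d(x)$. By Lemma 1(ii), we can choose $c_0\le\frac14$ so that on $B_s=B_s(x)$ the norm of every difference is within a factor $2$ of its value at $x$.

Choose the tree at $x$, and continue $\lambda_0,c_e,p_e$ holomorphically over $B_s$. Let $\delta_e$ denote the length of $e$ at $x$. On $B_s$ we have $|c_e|\le2\delta_e$, and the gap of $p_e$ is at least $\delta_e/2$.

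Number the edges of length at least $1/s$ so that $\delta_1\ge\dots\ge\delta_m$, and put $\delta_{m+1}=1/s$. For $1\le j\le m+1$ let
$$R_j=\phi-\lambda_0-\sum_{e<j}c_ep_e.$$
The eigenvalues of $R_j$ are $O(\delta_j)$ on $B_s$. We prove by induction on $j$ that, on $B_{4^{-j}s}$,

$$\nu(\phi)\le C\delta_j,\qquad\text{and if }j\le m,\quad |q_j|\le Ce^{-cs\delta_j}.$$

By the inductive hypothesis, on $B_{4^{1-j}s}$ we have
$$\sum_{e<j}|c_e||q_e|\le C/s\le C\delta_j.$$
By (6) and Lemma 2(i),
$$|[\phi^*,R_j]|\ge c\,\nu(R_j)^2-C\delta_j|R_j|\ge c'|R_j|^2-C\delta_j^2.$$
So (3) gives $\Delta|R_j|^2\ge c|R_j|^4-C\delta_j^4$. By (M1), $|R_j|\le C\delta_j$ on the ball of half the radius. By (6), $\nu(\phi)\le C\delta_j$ there.

If $j\le m$, Lemma 2 and (3) now give $|q_j|\le C$ and $\Delta|q_j|^2\ge c\delta_j^2|q_j|^2$ on that ball. Then (M2) completes the inductive step.

There are at most $r$ steps, and the last gives $\nu(\phi)(x)\le C/d(x)$.

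Finally, suppose $\delta_I(x)\ge1/d(x)$. Then $\nu(\phi)\le C\delta_I$ on $B_s$. The same application of Lemma 2, (3) and (M2) gives the bound on $q_I$. ∎

*Proof of Theorem A(a).* Use (5) with $\mathcal S=\{e:\delta_e\ge1/d\}$. Proposition 4 and (6) give $|R|\le C/d$. By (7),
$$|[\phi,\phi^*]|\le Cd^{-2}+C\sum_{\mathcal S}\delta_e^2e^{-cd\delta_e}\le Cd^{-2}.\qquad∎$$

## 5. The Morrey estimate

The function $d^{-2}$ is not integrable near $D_\phi$, so (b) does not follow from (a). Fix a ball $B_s$ with $s\le1$, and put $\tau=1/s$. We bound the integrals of the terms in Lemma 3.

**Lemma 5.** Let $U=U^0+U^1$ be continuous on $X\setminus D_\phi$, and let $g\ge0$ be measurable. Suppose that on $X\setminus D_\phi$:

- $\Delta U\ge g-C\tau^2$ in the sense of distributions;
- $U^0$ is locally Lipschitz with $|\nabla U^0|\le C/d$;
- $|U^1|\le C\log(2+\nu(\phi)/\tau)$;
- $\widetilde U=U+C\log|\mathfrak d_\phi|$ is bounded above, by a constant that may depend on the solution and on $s$.

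Then $\int_{B_s}g\le C's^{2n-2}$.

*Proof.* The set $D_\phi$ is polar and $\widetilde U$ is bounded above. By the removable singularity theorem for subharmonic functions, $\widetilde U$ is integrable and $\Delta\widetilde U\ge g-C\tau^2$ on all of $X$.

The function $U^0+C\log|\mathfrak d_\phi|$ has gradient $O(1/d)$ off $D_\phi$, by Lemma 1(ii). This gradient is integrable and $D_\phi$ has real codimension two, so the function lies in $W^{1,1}(X)$. By Proposition 4, $|U^1|\le C(1+s/d)$.

Test the differential inequality against a standard cutoff for $B_s\subset B_{2s}$. Integrate by parts once on $U^0+C\log|\mathfrak d_\phi|$ and twice on $U^1$. By Lemma 1(i),
$$\int_{B_s}g\le C\int_{B_{2s}}\Big(\frac1{s^2}+\frac1{sd}\Big)\le Cs^{2n-2}.\qquad∎$$

The functions below are sums over all eigenvalues or over all subsets $I$. They are therefore single-valued on $X\setminus D_\phi$.

**Lemma 6.** $\displaystyle\int_{B_s}\sum_{I:\ \delta_I>\tau}Q_I\le Cs^{2n-2}$.

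*Proof.* Locally put $p=p_I$, $k=k_I$, $f=|p|^2$ and $u_I=\operatorname{arccosh}(f/k)\ge0$. We first show that $\Delta u_I\ge Q_I$.

Since $\operatorname{tr}p^2=k$ is constant, $\operatorname{tr}(p\,\partial_Ap)=0$. Hence $\partial f=\operatorname{tr}\big((p^*-\frac kfp)\partial_Ap\big)$, and Cauchy–Schwarz gives
$$|\partial f|^2\le\frac{f^2-k^2}{f}\,|\partial_Ap|^2.$$
For $0<k'<k$, this and (3) yield
$$\Delta\operatorname{arccosh}\frac f{k'}=\frac{\Delta f}{(f^2-k'^2)^{1/2}}-\frac{f|\partial f|^2}{(f^2-k'^2)^{3/2}}\ge\frac{|[\phi^*,p]|^2}{(f^2-k'^2)^{1/2}}.$$
Letting $k'\uparrow k$ proves $\Delta u_I\ge Q_I$.

Put $h_I=2r\log(\tau/\delta_I)$. It is a maximum of functions $2r\log(\tau/|\sigma|)$, with $\sigma$ a difference. So $\Delta h_I\ge-C$ and $|\nabla h_I|\le C/d$. Define
$$U=\sum_I\max(u_I,h_I),\qquad U^0=\sum_I\max(0,h_I).$$
Each summand of $U$ has Laplacian at least $-C$, and it equals $u_I$ on the open set $\{\delta_I>\tau\}$. Therefore $\Delta U\ge\sum_{\delta_I>\tau}Q_I-C$.

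By Lemma 2(ii),
$$u_I\le C+2r\log(1+\nu/\delta_I)\le C+2r\log(1+\nu/\tau)+\max(0,h_I).$$
So $0\le U-U^0\le C\log(2+\nu/\tau)$.

For a fixed solution, $|\mathfrak d_\phi|/\delta_I$ is bounded, because $\mathfrak d_\phi$ is the product of the differences up to sign. Hence $U+2^{r+1}r\log|\mathfrak d_\phi|$ is bounded above. Lemma 5 applies. ∎

**Lemma 7.** $\displaystyle\int_{B_s}\nu(\phi)^2\le Cs^{2n-2}$.

*Proof.* For an eigenvalue $\lambda$ put $N=(\phi-\lambda)/\tau$. For $1\le k\le r$ consider the nowhere vanishing local holomorphic section
$$\xi_{\lambda,k}=(1,N,\wedge^2N,\dots,\wedge^kN)\quad\text{of}\quad\bigoplus_{l=0}^k\operatorname{End}(\wedge^lE)\otimes L^l .$$
Set $U=\sum_\lambda\sum_k\log|\xi_{\lambda,k}|^2$.

Fix a point and $\lambda$. Choose orthonormal bases $(v_a)$ and $(w_a)$ with $Nv_a=\sqrt{y_a}\,w_a$ and $y_1\ge\dots\ge y_r\ge0$. Let $G_k$ be the sum of the elementary symmetric polynomials of degrees $0,\dots,k$. Then

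$$|\xi_{\lambda,k}|^2=G_k(y),\qquad\prod_{a\le k}(1+y_a)\le G_k(y)\le C\prod_{a\le k}(1+y_a).\tag{8}$$

Let $\Xi=[\phi,\phi^*]=\tau^2[N,N^*]$, and let $\Xi^{(l)}$ be its action on $\wedge^lE$ as a derivation. In the induced bases,
$$\langle[\Xi^{(l)},\wedge^lN],\wedge^lN\rangle=\sum_{|J|=l}\Big(\prod_{b\in J}y_b\Big)\sum_{a\in J}\big(\langle\Xi w_a,w_a\rangle-\langle\Xi v_a,v_a\rangle\big).$$
Put $t_{ab}=|\langle w_a,v_b\rangle|^2$. Then
$$\langle\Xi w_a,w_a\rangle=\tau^2\sum_b(y_a-y_b)t_{ab},\qquad\langle\Xi v_b,v_b\rangle=\tau^2\sum_a(y_a-y_b)t_{ab}.$$
With $g_a=\sum_ky_a\,\partial_{y_a}\log G_k(y)$, inequality (2) therefore gives

$$\Delta\sum_k\log|\xi_{\lambda,k}|^2\ge\tau^2\sum_{a,b}(g_a-g_b)(y_a-y_b)t_{ab}-C.\tag{9}$$

Let $a<b$, and let $y'$ be $y$ with the entries $a$ and $b$ omitted. Then
$$g_a-g_b=(y_a-y_b)\sum_k\frac{G_{k-1}(y')}{G_k(y)}\ge c\,\frac{y_a-y_b}{1+y_a},$$
where we kept only the term $k=a$ and used (8). Consequently
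$$(g_a-g_b)(y_a-y_b)\ge c\,(\sqrt{y_a}-\sqrt{y_b})^2\frac{y_a}{1+y_a}\ge c\big((\sqrt{y_a}-\sqrt{y_b})^2-1\big).$$
We also have
$$\sum_{a,b}(\sqrt{y_a}-\sqrt{y_b})^2t_{ab}=|(NN^*)^{1/2}-(N^*N)^{1/2}|^2.$$
Summing (9) over $\lambda$ and applying Lemma 2(iv), we obtain
$$\Delta U\ge c\,\nu(\phi)^2-C\tau^2.$$

Now put
$$U^0=\sum_\lambda\sum_k\log G_k\big(\tau^{-2}|\lambda_1-\lambda|^2,\dots,\tau^{-2}|\lambda_r-\lambda|^2\big).$$
The polynomials $G_k$ have nonnegative coefficients, so Lemma 1(ii) gives $|\nabla U^0|\le C/d$. The ordered singular values of $N$ differ by at most $\nu/\tau$ from those of its diagonal part in a Schur basis. By (8), $|U-U^0|\le C\log(2+\nu/\tau)$. Finally, $U$ is bounded for a fixed solution. Lemma 5 applies. ∎

Lemmas 3, 6 and 7 prove Theorem A(b).

## 6. The heat flow and the curvature estimate

On the holomorphic bundle $\mathcal E=(E,\bar\partial_A)$ consider the flow
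$$H_t^{-1}\partial_tH_t=-\Theta_t,\qquad\Theta_t=\sqrt{-1}\Lambda F_t-\mu,\qquad H_0=H,$$
where $F_t$ is the Chern curvature of $H_t$. Norms at time $t$ are taken with $H_t$. By Donaldson [Do], the flow exists for all time and $(\partial_t-\Delta)|\Theta_t|\le0$ weakly. Note that $\Theta_0=-[\phi,\phi^*]$.

**Proposition 8.** For $0<t\le2$,
$$\|\Theta_t\|_{L^1}\le C,\qquad|\Theta_t|\le\frac C{t+d^2},\qquad\|F_t\|_{L^2}^2\le\frac Ct .$$
Moreover,
$$C^{-1}d^CH_1\le H\le Cd^{-C}H_1.\tag{10}$$

*Proof.* We have $|\Theta_t|\le e^{t\Delta}|\Theta_0|$. Theorem A(b) gives the $L^1$ bound.

The heat kernel is at most $Ct^{-n}e^{-c\operatorname{dist}^2/t}$. Summing Theorem A(b) over dyadic annuli gives $|\Theta_t|\le C/t$. The same sum shows that the complement of $B_{d(x)/2}(x)$ contributes at most $Ct^{-1}e^{-cd(x)^2/t}\le Cd(x)^{-2}$ at $x$. The ball itself contributes at most $Cd(x)^{-2}$, by Theorem A(a). This proves the pointwise bound. Integrating it over $t\in[0,1]$ gives (10).

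For $n\ge2$,
$$\operatorname{tr}(F_t\wedge F_t)\wedge\frac{\omega^{n-2}}{(n-2)!}=(|F_t|^2-|\Lambda F_t|^2)\,\mathrm{vol},\tag{11}$$
and the integral of the left side is topological. For $n=1$ we have $|F_t|=|\Lambda F_t|$. In both cases
$$\|F_t\|^2_{L^2}\le C+C\|\Theta_t\|_{L^1}\|\Theta_t\|_{L^\infty}\le C/t.\qquad∎$$

*Proof of Theorem A(c).* Choose a cutoff $0\le\chi\le1$ that equals $1$ on $\{d\ge\varepsilon\}$, is supported in $\{d\ge\varepsilon/2\}$, and satisfies $|\nabla\chi|^2+|\nabla^2\chi|\le C\varepsilon^{-2}$. The $L^1$ and pointwise bounds give

$$\int_{\operatorname{supp}\chi}\big(|\Theta_t|^2+|\Lambda F_t|^2\big)\le C\varepsilon^{-2}\qquad(0\le t\le1).\tag{12}$$

For $n=1$ this is the required $L^2$ estimate. For $n\ge2$ put
$$y(t)=\|\chi^2F_t\|_{L^2},\qquad J(t)=y(t)^2-\int\chi^4|\Lambda F_t|^2.$$
Since $\partial_tF_t=-\bar\partial\partial_{H_t}\Theta_t$, the Bianchi identity gives
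$$\partial_t\operatorname{tr}(F_t\wedge F_t)=-2\bar\partial\partial\operatorname{tr}(\Theta_tF_t).$$
Use (11), integrate by parts twice, and apply (12):
$$|J'(t)|\le C\varepsilon^{-2}\int\chi^2|\Theta_t||F_t|\le C\varepsilon^{-3}y(t).$$
Let $y_*$ be the maximum of $y$ on $[0,\varepsilon^2]$. By Proposition 8, $J(\varepsilon^2)\le C\varepsilon^{-2}$. Integrating backwards from $t=\varepsilon^2$ and using (12), we get
$$y_*^2\le C\varepsilon^{-2}+C\varepsilon^{-1}y_*.$$
Hence $y(0)\le C/\varepsilon$.

By Lemma 1(i) and Chebyshev's inequality, $\operatorname{vol}\{|F_A|>t\}\le C\varepsilon^2+C\varepsilon^{-2}t^{-2}$. For $t\ge1$ take $\varepsilon=t^{-1/2}$. The case $t<1$ is trivial. ∎

## 7. Proof of Theorem B

We use the following known results.

**(U) Uhlenbeck compactness** ([UY, Theorem 5.2]; see also [SW, §2]). Consider integrable unitary connections on $(E,H)$ with $|\Lambda F_i|$ uniformly bounded, and fix $p>2n$. Along a subsequence there is a closed set $Z$ of finite $\mathcal H^{2n-4}$-measure, empty if $n=1$, off which the connections converge weakly in $W^{1,p}_{\rm loc}$ up to gauge. There is $\varepsilon_0>0$ such that, for each $x\in Z$ and all small $s$,
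$$\liminf_i s^{4-2n}\int_{B_s(x)}|F_i|^2\ge\varepsilon_0.\tag{13}$$

**(BS1) Interior estimate** ([BS, Proposition 1]). Let $h$ be a Hermitian metric on the trivial holomorphic bundle over a ball. Bounds on $h$, $h^{-1}$ and $\Lambda F_h$ give interior $C^{1,\alpha}$ bounds on $h$.

**(BS2) Extension** ([BS, Theorem 2]). Suppose a Hermitian holomorphic bundle is defined off a closed set of finite $\mathcal H^{2n-4}$-measure, with $F\in L^2$ and $\Lambda F\in L^\infty$. Then it extends to a reflexive sheaf. On the locally free locus, the metric extends to a $W^{2,p}_{\rm loc}$ metric for every finite $p$.

Write $\mathcal E_i=(E,\bar\partial_{A_i})$. Let $H_i$ be its given metric, and let $K_i$ be the metric obtained by running the flow of §6 to time $1$. We pass to subsequences freely, and constants may now depend on the sequence.

We may assume that $\ell$ is constant and that $\mathfrak d_{\phi_i}/\|\mathfrak d_{\phi_i}\|\to\mathfrak d\ne0$ in the finite-dimensional space $H^0(X,L^\ell)$. Let $D=\{\mathfrak d=0\}$ and $d=\min\{1,\operatorname{dist}(\cdot,D)\}$. Every neighbourhood of $D$ eventually contains $D_{\phi_i}$. So on each compact $Y\subset X\setminus D$ we have $d_{\phi_i}\ge d/2$ for large $i$.

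### Step 1. Convergence of the metrics $K_i$

By Proposition 8, (U) applies to $(\mathcal E_i,K_i)$. This defines $Z$.

We claim that every point outside $Z$ has a neighbourhood on which the $\mathcal E_i$ have holomorphic frames with $K_i^{\pm1}$ uniformly bounded. Here is the standard argument. By (U) there are local unitary frames with uniformly bounded connection forms, and by approximation we may take these frames smooth. After rescaling a small coordinate ball to unit size, the $(0,1)$-part $\mathsf a$ of the connection form is uniformly small.

Let $\mathcal T$ be Henkin's operator on the ball [HL]. It is bounded on continuous forms and satisfies $\bar\partial\mathcal T+\mathcal T\bar\partial=\mathrm{id}$ in positive degree. Integrability gives $\bar\partial(\mathsf ag)=-\mathsf a\wedge(\bar\partial g+\mathsf ag)$. Hence $g\mapsto1-\mathcal T(\mathsf ag)$ is a contraction for the norm $\|g\|_\infty+\|\bar\partial g\|_\infty$. Its fixed point $g$ is close to $1$. The form $w=\bar\partial g+\mathsf ag$ satisfies $w=-\mathcal T(\mathsf a\wedge w)$, so $w=0$. Thus $g$ is the required frame.

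Next we show:

> $(*)$ In any holomorphic frames in which $K_i^{\pm1}$ are uniformly bounded, the $K_i$ are bounded in $C^\infty_{\rm loc}$.

For $t\in[\frac12,2]$ we have $|\Theta_t|\le C$. So the flowing metrics $h$, their inverses and $\partial_th$ are bounded on this time interval. By (BS1), $h$ is bounded in $C^{1,\alpha}$ in space. By interpolation, $\nabla h$ is then uniformly Hölder in space and time. The flow has the form $(\partial_t-\Delta)h=\mu h+h^{-1}*\nabla h*\nabla h$. Parabolic Schauder estimates give $(*)$.

The transition matrices between our frames are bounded and holomorphic. By Montel's theorem and a diagonal argument, they converge together with the $K_i$. This defines $(\mathcal E_\infty,K_\infty)$ on $X\setminus Z$, with $F_{K_\infty}\in L^2$ and $\Lambda F_{K_\infty}\in L^\infty$. By (BS2), $\mathcal E_\infty$ extends to a reflexive sheaf on $X$.

### Step 2. The set $Z$ is analytic

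We follow the strategy of Tian [Ti]. If $n\le2$ then $Z$ is finite, so assume $n\ge3$. Let $X'$ be the locally free locus of $\mathcal E_\infty$. Its complement is analytic of codimension at least three and lies in $Z$. On $X'$ we have $F_{K_\infty}\in L^p_{\rm loc}$ for all finite $p$.

Along a subsequence, define on $X'$ the current
$$T=\lim_i\operatorname{tr}(F_{K_i}\wedge F_{K_i})-\operatorname{tr}(F_{K_\infty}\wedge F_{K_\infty}).$$
It is a closed real $(2,2)$-current of finite mass, supported in $Z$. By (11) and dominated convergence for $|\Lambda F_{K_i}|^2$, its trace measure is
$$\lim_i|F_{K_i}|^2\mathrm{vol}-|F_{K_\infty}|^2\mathrm{vol}\ \ge0.$$

A locally normal $k$-current concentrated on a set of finite $\mathcal H^k$-measure is rectifiable, with real multiplicity [AK, Theorem 8.7]. So $T$ is rectifiable. Since it has type $(2,2)$, its tangent planes are invariant under multiplication by unit complex numbers, and are therefore complex. Its trace measure is nonnegative, so $T$ is positive.

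By (13) and the $L^p$ bounds on $F_{K_\infty}$, the Lelong number of $T$ is at least $c\varepsilon_0$ at every point of $Z\cap X'$. It vanishes elsewhere. By Siu's theorem [De, Ch. III], $Z\cap X'$ is analytic. As the support of a rectifiable $(2n-4)$-current, of finite $\mathcal H^{2n-4}$-measure, it has pure dimension $n-2$. By Remmert–Stein, its closure in $X$ is analytic. Hence
$$Z=\overline{Z\cap X'}\cup(X\setminus X')$$
is analytic of codimension at least two.

### Step 3. The clusters

Let $\kappa^i_1\ge\dots\ge\kappa^i_\ell$ be the means in Lemma 1 for $\phi_i$. We may assume that $\kappa^i_m\to+\infty$ for $m\le m_0$ and that $\kappa_m^i$ is bounded above for $m>m_0$. Put $\gamma_i=\exp\kappa^i_{m_0}$, or $\gamma_i=i$ if $m_0=0$.

By Lemma 1(iii), on a compact $Y\subset X\setminus D$ and for large $i$, every difference satisfies

$$|\sigma|\le Cd^{-C}\qquad\text{or}\qquad|\sigma|\ge C^{-1}\gamma_id^{C},\tag{14}$$

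with $C$ independent of $Y$. So for large $i$ the condition $|\lambda-\lambda'|\le\gamma_i^{1/2}$ is an equivalence relation on the spectrum, and it is preserved by local continuation of eigenvalues. Its classes are the clusters. They do not depend on $Y$.

By (14), distinct clusters and their means are at least $\gamma_i/C_Y$ apart. Proposition 4 gives the exponential bound on $P_{i,a}-P_{i,a}^*$. By (3),
$$2|\nabla_{A_i}P_{i,a}|^2\le\Delta|P_{i,a}-P_{i,a}^*|^2.$$
Integrating against a cutoff on a slightly larger compact set gives the gradient bound.

To bound $\psi_i$, fix $x\in Y$ and take a minimal spanning tree on the means $\zeta_{i,a}(x)$. On a ball about $x$ whose radius is independent of $i$, this gives

$$\phi_i=\zeta_0+\sum_ec_ep_e+\psi_i.\tag{15}$$

Each $p_e$ is a sum of cluster projectors, and $\delta_e:=|c_e(x)|\ge\gamma_i/C_Y$. The clusters have diameter at most $C_Y$. So by Lemma 1(ii), both $|c_e|$ and the gap of $p_e$ as a spectral projector of $\phi_i$ are comparable to $\delta_e$ on the ball. Proposition 4 gives

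$$|q_e|\le Ce^{-\delta_e/C_Y}.\tag{16}$$

By (6), $\nu(\psi_i)\le C/d+o(1)$. By (14), the eigenvalues of $\psi_i$ are $O(d^{-C})$. Hence

$$|\psi_i|\le Cd^{-C}\quad\text{on }Y\text{ for large }i,\tag{17}$$

with $C$ independent of $Y$. This proves part 1.

### Step 4. Smooth convergence

Work on a small ball in $X^\circ$, in the frames of Step 1. By (10), $H_i^{\pm1}$ are bounded. By Theorem A(a) and (BS1), $H_i$ is bounded in $C^{1,\alpha}$.

In (15), the quantities $p_e$, $\psi_i$ and $c_e/\delta_e$ are bounded and holomorphic, so they are bounded in $C^\infty_{\rm loc}$.

Suppose that $H_i$ is bounded in $C^{k,\alpha}_{\rm loc}$ for some $k\ge1$. Then so are $p_e^*$ and $\psi_i^*$. Interpolating with (16) shows that $q_e$ is exponentially small in $\delta_e$ in $C^{k-1,\alpha}_{\rm loc}$. Formula (7) then gives, locally,

$$\big\|[\phi_i,\phi_i^*]-[\psi_i,\psi_i^*]\big\|_{C^{k-1,\alpha}}\le C\sum_e\delta_e^2e^{-c\delta_e}\longrightarrow0.\tag{18}$$

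So $\Lambda F_{H_i}$ is bounded in $C^{k-1,\alpha}_{\rm loc}$. Since $F_{H_i}=\bar\partial(H_i^{-1}\partial H_i)$, the same is true of $\Delta H_i$. Schauder estimates bound $H_i$ in $C^{k+1,\alpha}_{\rm loc}$.

By induction and a diagonal argument, $H_i$, $\psi_i$ and $P_{i,a}$ converge smoothly in our frames on $X^\circ$. A partition of unity patches the identifications of frames into isomorphisms $\mathcal E_\infty\to\mathcal E_i$ of smooth bundles over an exhaustion of $X^\circ$. These tend smoothly to the identity in the frames. Their unitary parts in the polar decomposition give the required gauges.

By (18), $(A_\infty,\psi_\infty)$ solves (1). The $P_a$ are holomorphic and self-adjoint, hence parallel, and they commute with $\psi_\infty$. Since $\nabla_{A_i}P_{i,a}=\partial_{A_i}(P_{i,a}-P_{i,a}^*)$, interpolation gives the exponential decay of all covariant derivatives.

By (3), $\Delta|\phi_i|^2\ge-C|\phi_i|^2$, so $\sup|\rho_i|\le C$. Hence $\rho_i$ subconverges smoothly on $X^\circ$ to some $\rho$, and $\|\rho\|_{L^2}=1$ by dominated convergence. If $\|\phi_i\|_{L^2}\to\infty$, then $\psi_i/\|\phi_i\|_{L^2}\to0$. So $\rho=\sum\zeta_aP_a$ with $\zeta_a=\lim\zeta_{i,a}/\|\phi_i\|_{L^2}$. This proves part 2.

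### Step 5. Extension

The comparison of $H_\infty$ with $K_\infty$ is the limit of (10). By (17) and the bound on $\rho$, both $\psi_\infty$ and $\rho$ are $O(d^{-C})$ with respect to $K_\infty$. Since $|\mathfrak d|\le Cd$, they become bounded after multiplication by a power of $\mathfrak d$. These products extend across $D\setminus Z$ by Riemann's theorem, and across $Z$ by reflexivity. This proves part 3.

### Step 6. Clusters of rank one

If all clusters have rank one, then $\psi_i=0$, so $A_\infty$ is Hermitian–Yang–Mills. We show that a point $x\notin D$ does not lie in $Z$.

Take a small coordinate ball $B\Subset X\setminus D$ about $x$. Let $P=P_{i,a}$, let $e$ be a holomorphic frame of the line bundle $\operatorname{im}P$ near $\overline B$, and put $\varphi=\log|e|^2_{H_i}$. The Gauss–Codazzi formula reads
$$\sqrt{-1}\partial\bar\partial\varphi=-\langle\sqrt{-1}F_{A_i}e,e\rangle/|e|^2+\eta.$$
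Here $\eta\ge0$, and $\Lambda\eta$ is the squared norm of the second fundamental form. Differentiating $Pe=e$ and using (3), we get $\Lambda\eta\le|\partial_{A_i}P|^2\le\Delta|P|^2$. Theorem A and part 1 now give
$$\|\partial\bar\partial\varphi\|_{L^1(B)}\le C,\qquad-C\le\Delta\varphi\le C+\Delta|P|^2.$$

Solve $\Delta v=\Delta\varphi$ on $B$ with $v|_{\partial B}=0$. Since $|P|\le C$, the maximum principle applied to $v$ and to $v-|P|^2$ gives $|v|\le C$.

The form $\theta=\sqrt{-1}\partial\bar\partial(\varphi-v)$ is closed and satisfies $\Lambda\theta=0$. By the Kähler identities it is harmonic. It is also uniformly bounded as a distribution of order two, so it is bounded in $C^\infty_{\rm loc}(B)$. On a smaller ball, the local $\partial\bar\partial$-lemma gives $\theta=\sqrt{-1}\partial\bar\partial w$ with $w$ real and uniformly bounded. Then $\varphi-v-w=\log|f|^2$ for a nowhere vanishing holomorphic function $f$. The frame $e/f$ has norm bounded above and below.

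Do this for every $a$. Since the $P_{i,a}$ are bounded, we obtain holomorphic frames of $\mathcal E_i$ near $x$ in which $H_i^{\pm1}$ are bounded. By (10), $K_i^{\pm1}$ are bounded too. By $(*)$, $F_{K_i}$ is uniformly bounded near $x$. So (13) fails and $x\notin Z$.

Finally, suppose that $\|\phi_i\|_{L^2}\to\infty$ and that the characteristic polynomials of $\rho_i$ converge to one with discriminant locus $\Delta_{b_\infty}\ne X$. Then $\ell=r(r-1)$ and $D=\Delta_{b_\infty}$. At a fixed point off $D$, all differences are comparable to $\|\phi_i\|_{L^2}$. By Lemma 1(iii), so are all the numbers $\exp\kappa^i_m$. Thus every cluster has rank one and $\gamma_i\asymp\|\phi_i\|_{L^2}$. This proves part 4 and completes the proof of Theorem B. ∎

*Proof of Corollary C.* The sections $\det\rho_i$ are bounded, so they subconverge to some $q\in H^0(X,L^2)$. By part 2, $\rho$ is normal, trace-free and not identically zero. Hence $q=\det\rho\ne0$, and part 4 applies. ∎

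## 8. Sharpness

**The exponents in Theorem A cannot be improved.** Let $X$ be a curve of genus at least two and let $q$ be a quadratic differential with a simple zero. Take the solutions on the Hitchin section [Hi] with $\det\phi_t=tq$, and let $t\to\infty$.

Suppose $F_{A_t}$ were bounded in $L^p$ for some $p>1$. By [U], a subsequence of the connections would converge weakly in $W^{1,p}$ on all of $X$, up to gauge. Then $\rho_t$ would converge uniformly to a holomorphic field $\rho$. By Theorem B and continuity, $\rho$ is normal everywhere, and $\det\rho$ is a nonzero multiple of $q$. At a zero of $q$, the matrix $\rho$ is normal and nilpotent, so it vanishes. Then $\det\rho$ vanishes to order at least two, a contradiction.

Improving any exponent in Theorem A would give such an $L^p$ bound. For the weak-type estimate this is immediate. For the others it follows by summing over the shells $\{2^{-j-1}<d_\phi\le2^{-j}\}$, using Lemma 1(i) and Theorem A(a). Products with flat tori give examples in every dimension.

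**The residual field $\psi_\infty$ is necessary.** On the same curve, fix a degree zero solution with $[\phi,\phi^*]\not\equiv0$. Take its direct sum with the trivial line bundle carrying the Higgs field $t\sigma$, where $0\ne\sigma\in H^0(X,K_X)$. As $t\to\infty$ the Higgs fields diverge, while the connection is constant and is not Hermitian–Yang–Mills.
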